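# The Calderón problem with disjoint data on bordered Riemann surfaces. An interlacing criterion for potentials and measurable conductivities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the inverse boundary problem in which the input is supported in an open set $A$ of the boundary and the response is read on another open set $B$. On a bordered Riemann surface of genus $g$, these data determine a bounded potential when $A$ and $B$ alternate $2g+2$ times along a boundary circle. On a simply connected domain we solve the problem for all $A$ and $B$: uniqueness holds if and only if the two sets interlace. This settles, for such domains, a question of Kenig and Salo. The same criterion is necessary and sufficient for bounded measurable conductivities.

**Key words**: Dirichlet-to-Neumann operator, disjoint data, double of a Riemann surface, quasiconformal maps

**Classification**: 35R30, 30F15, 30C62, 58J32

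## 1 Statements

Since Calderón's paper [5] of 1980, one asks what the Cauchy data of an elliptic equation reveal about the interior of a body. In dimension two this is a question of complex analysis. Henkin and Michel recover a bordered Riemann surface from its Dirichlet-to-Neumann operator by solving a complex Plateau problem [10], and then recover a conductivity on it [11]. The same inverse problem is one of the motivations for their study [12] of Green functions and Hartogs–Severi extension. In these works the voltage is imposed and the current is read on the same set. Here the two sets are arbitrary.

Let $M$ be a compact connected bordered Riemann surface of genus $g$, with a smooth conformal metric. Let $A,B$ be nonempty open subsets of $\partial M$. For $q\in L^\infty(M,\mathbb C)$, let $\mathcal E_q(A)$ be the space of $H^1$ solutions of $\Delta u=qu$ whose boundary values belong to $C_c^\infty(A)$, and set
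$$C_q(A,B)=\{(u|_{\partial M},\partial_\nu u|_B)\ ;\ u\in\mathcal E_q(A)\}.$$

Uniqueness of $q$ from full data in the plane goes back to Bukhgeim [4]. For $A=B$ and regular potentials it was proved by Imanuvilov, Uhlmann and Yamamoto [13], and on surfaces by Guillarmou and Tzou [8]. Kenig and Salo [16] ask whether it holds for bounded potentials and arbitrary disjoint $A$ and $B$.

Two results come closest. On a simply connected domain, [14] gives uniqueness for potentials of class $C^{2+\alpha}$ when $A$ and $B$ each consist of two arcs and the four arcs alternate. In the other direction, Daudé, Kamran and Nicoleau [7] give counterexamples on cylinders, with $A$ and $B$ on different ends.

For a component $C$ of $\partial M$, let $n(C)$ be the supremum of the integers $n$ for which $C$ carries distinct points $a_1,b_1,\dots,a_n,b_n$, in this cyclic order, with $a_i\in A$ and $b_i\in B$. Put
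$$\iota(A,B)=\sum_C\max(n(C)-1,0).$$
We say that $A$ and $B$ **interlace** if $\iota(A,B)>0$. Overlapping sets have $\iota=\infty$.

**Theorem 1 (Uniqueness from alternating data).** *If $\iota(A,B)>2g$ and $q_1,q_2\in L^\infty(M,\mathbb C)$ satisfy $C_{q_1}(A,B)=C_{q_2}(A,B)$, then $q_1=q_2$.*

In particular, interlacing is sufficient on every smoothly bounded planar domain. From now on, $\Omega$ denotes a bounded simply connected planar domain with smooth boundary, and $A,B\subset\partial\Omega$ when $\Omega$ is concerned.

**Theorem 2 (Interlacing criterion for potentials).** *The map $q\mapsto C_q(A,B)$ is injective on $L^\infty(\Omega,\mathbb C)$ if and only if $A$ and $B$ interlace. If they do not interlace, then:*

*(a) there is a one-parameter family of distinct real bounded potentials with the same data, none of which has $0$ as a Dirichlet eigenvalue;*

*(b) there are two distinct real potentials in $C^\infty(\overline\Omega)$ with the same data.*

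A **conductivity** is a measurable field $\sigma$ of real symmetric matrices with $K^{-1}\le\sigma\le K$ for some $K$. For a boundary current $\phi$ of mean zero, let $u_\phi$ solve $\operatorname{div}\sigma\nabla u=0$ with conormal derivative $\phi$. The **transfer form** of $\sigma$ on $(A,B)$ is
$$(\phi,\psi)\longmapsto\int_{\partial\Omega}u_\phi\,\psi\,ds,\qquad \phi\in C_c^\infty(A),\ \psi\in C_c^\infty(B)\ \text{ of mean zero}.$$
Thus current is injected through $A$, the rest of the boundary is insulated, and voltage differences are read on $B$. A quasiconformal map $\Psi$ acts by $\Psi_*\sigma=(D\Psi\,\sigma\,D\Psi^t/\det D\Psi)\circ\Psi^{-1}$.

Astala and Päivärinta [3] proved that full data determine a scalar conductivity. We shall use the anisotropic form of their result.

**Theorem** (Astala–Lassas–Päivärinta [2]). *Two conductivities on $\Omega$ with the same full Dirichlet-to-Neumann map differ by a quasiconformal homeomorphism of $\overline\Omega$ that fixes $\partial\Omega$ pointwise.*

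Harrach [9] recently obtained uniqueness for scalar conductivities when $A=B$. On simply connected domains he does so by recovering the full data from the local data. No overlap is needed in the next statement.

**Theorem 3 (Interlacing criterion for measurable conductivities).** *If $A$ and $B$ interlace and $\sigma,\tilde\sigma$ have the same transfer form on $(A,B)$, then $\tilde\sigma=\Psi_*\sigma$ for a quasiconformal homeomorphism $\Psi$ of $\overline\Omega$ that fixes $A\cup B$ pointwise. If both conductivities are scalar, they are equal.*

*If $A$ and $B$ do not interlace, there are distinct scalar conductivities, smooth on $\overline\Omega$ except at two boundary points, with the same transfer form on $(A,B)$.*

**Remarks.**

**1.** The size of the sets plays no part. Four arbitrarily short arcs give uniqueness, while two complementary arcs do not.

**2.** The insulating condition in Theorem 3 matters. With a grounded boundary there is an additional gauge, of the kind found in [7]. If $A\cap B=\emptyset$ and $c>0$ is harmonic and equal to $1$ on $A\cup B$, then $u\mapsto u/c$ identifies the data of the conductivities $1$ and $c^2$.

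**3.** We do not claim that $\iota>2g$ is necessary on other surfaces. Higher dimensions are not treated.

Theorem 3 rests on an extension phenomenon of Hartogs type. Let $N_\sigma$ be the Neumann function. For boundary points with $\{a,a'\}\cap\{b,b'\}=\emptyset$, define the transfer resistance
$$r_\sigma(a,a';b,b')=N_\sigma(a,b)-N_\sigma(a,b')-N_\sigma(a',b)+N_\sigma(a',b').$$

**Proposition 4 (Extension of transfer resistances).** *Suppose that $A$ and $B$ interlace and that $r_\sigma=r_{\tilde\sigma}$ on $A^2\times B^2$. Then there is a quasiconformal homeomorphism $\Psi$ of $\overline\Omega$, fixing $A\cup B$ pointwise, such that*
$$r_\sigma(a,a';x,x')=r_{\tilde\sigma}(a,a';\Psi x,\Psi x')\qquad(a,a'\in A,\ \ x,x'\in\partial\Omega\setminus\{a,a'\}).$$

The solutions used for Theorem 1 adapt those of Bukhgeim [4], and holomorphic phases with interior critical points come from [4, 8, 13, 14]. In place of stationary phase, we read the data as Fourier coefficients of a measure on a torus and prove a statement of F. and M. Riesz type. Theorem 2 uses the classical double Moutard transformation (see [19]). Proposition 4 uses Chebyshev systems and the degree elevation familiar from Bernstein polynomials. The related total positivity of planar boundary kernels is due to Ingerman and Morrow [15].

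## 2 Proofs of the results

### 2.1 Proof of Theorem 1

By shrinking $A$ and $B$, we may assume that they are disjoint. Let $k$ be the number of components of $\partial M$. The double $X$ of $M$ has genus $\hat g=2g+k-1$ and an antiholomorphic involution $\tau$ whose fixed set is $\partial M$.

A conformal change of metric multiplies $q$ and $\partial_\nu$ by smooth positive functions. We may therefore use a smooth $\tau$-invariant metric on $X$, with area form $dV$. Extend $q_1,q_2$ evenly and put $Q=q_1-q_2$. We fix $w_0\in M\setminus\partial M$ and prove that $Q=0$ almost everywhere near $w_0$.

#### 2.1.1 The phases

A meromorphic function $R$ on $X$ is *real* if $R\circ\tau=\bar R$. It is *admissible* if it is real and nonconstant, its zeros are simple and lie in $B$, and its poles are simple and lie in $A$.

**Lemma 5.** *There are admissible functions $R_1,\dots,R_d$ such that:*

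*(i) for $w$ near $w_0$, the origin is interior to the convex hull of the covectors $d\log|R_j|(w)$;*

*(ii) the map $(R_j/\bar R_j)_{j\le d}$ is an injective immersion on an open set $X_0\subset X$ of full measure.*

**Proof.** Let $G$ be the symmetric Green function of $X$, with singularity $\log\operatorname{dist}$. We first show that $0$ is interior to the convex hull of the covectors
$$d_wG(w_0,b)-d_wG(w_0,a),\qquad a\in A,\ b\in B.\tag{1}$$

Otherwise there is a nonzero tangent vector $\xi$ at $w_0$ such that $h(x)=d_wG(w_0,x)\cdot\xi$ satisfies $\sup_Ah\le\inf_Bh$. The function $h_1=h+h\circ\tau$ is harmonic except for dipoles at $w_0$ and $\tau w_0$. Hence $\partial h_1$ is a meromorphic differential with two double poles, and it has $2\hat g+2=4g+2k$ zeros.

The normal derivative of $h_1$ vanishes on $\partial M$, so each critical point of $h_1|_{\partial M}$ is one of these zeros. In particular $h_1$ is constant on no arc. After moving the alternating points slightly, we have $h_1(a_i)<h_1(b_j)$ for all $i,j$. So $h_1|_C$ has at least $2\max(n(C),1)$ critical points. This gives $2k+2\iota\le 4g+2k$, a contradiction.

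Next, given $a\in A$ and $b\in B$, we construct an admissible function with all its poles near $a$ and all its zeros near $b$. Let $J^\tau$ be the fixed group of $\tau$ in the Jacobian. It is a compact Lie group of dimension $\hat g$, in which torsion points are dense. Consider the Abel map
$$(\partial M)^{2n}\longrightarrow J^\tau,\qquad (y_i,x_i)\longmapsto\Big[\sum y_i-\sum x_i\Big].$$
It is a submersion wherever at least $2\hat g+1$ of the $y_i$ are distinct, because no nonzero holomorphic differential vanishes at so many points.

Choose $2\hat g+1$ distinct points near $b$ and as many near $a$, such that the resulting class is torsion. Repeating each point sufficiently many times gives a configuration in the fibre over $0$, and this fibre is smooth there. Give the copies of each point distinct velocities with sum zero. This vector is tangent to the fibre, and moving along the fibre in its direction separates all the points. By Abel's theorem we obtain a function $R$ with the required divisor. After multiplication by a constant it is real.

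Since $\log|R|=\sum G(\cdot,y_i)-\sum G(\cdot,x_i)+\text{const}$, the covector $d\log|R|(w_0)/\deg R$ is as close to (1) as we wish. Finitely many such functions satisfy (i), and (i) survives if the list is enlarged.

Let $R$ be one of them. Its degree is at least $2\hat g+1$, so its polar divisor is very ample. Let $f_1,\dots,f_s$ be a real basis of the corresponding space of functions. For small $\epsilon>0$, add to the list the admissible functions $R+\epsilon$, $R+\epsilon f_i$ and $R+\epsilon f_i+\epsilon$. A nonreal number $\zeta$ is determined by $\zeta/\bar\zeta$ and $(\zeta+\epsilon)/(\bar\zeta+\epsilon)$, and these two functions are local coordinates. Therefore (ii) holds on the set where all the $R_j$ are finite and nonreal and $dR\ne0$. ∎

Let $\Lambda$ be the free abelian group generated by the divisors $D_j$ of the $R_j$, and let $\Lambda^+$ be the semigroup they generate. Let $\mathbb G$ be the torus dual to $\Lambda$. We write $\theta^D$ for the pairing and $\hat\mu(D)=\int\theta^D\,d\mu$.

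For $D\in\Lambda$, let $F_D$ be a real function with divisor $D$. The function $e_D=F_D/\bar F_D$ depends only on $D$. The formula $\Theta(z)^D=e_D(z)$ defines a real analytic map $\Theta$ into $\mathbb G$, on the complement of a finite subset of $X$. It is an injective immersion on $X_0$.

Let $\mathcal I$ be the set of complex measures on $\mathbb G$ whose total variation gives no mass to any two-dimensional submanifold. It is a closed ideal for convolution.

**Lemma 6.** *We have $\dim\mathbb G\ge3$. The image of an integrable density on $X^n$ under $(z_i)\mapsto\prod\Theta(z_i)^{\pm1}$ belongs to $\mathcal I$ if $n\ge2$, and to $L^1(\mathbb G)$ if $n\ge\dim\mathbb G$.*

**Proof.** A nonzero linear form on the Lie algebra of $\mathbb G$ is a nonzero real divisor $\sum c_jD_j$. Its composition with $d\Theta$ is $2\operatorname{Im}\sum c_j\,dR_j/R_j$, which is not identically zero. So the planes $d\Theta(T_zX)$ span the Lie algebra.

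Take $w\in X_0$ near $w_0$. By (i) and the Cauchy–Riemann equations, there are $c_j>0$ with
$$\sum c_j\,d\arg R_j(w)=0.\tag{2}$$
The divisor $\sum c_jD_j$ is nonzero because $A\cap B=\emptyset$. Thus $d\Theta_w$ has rank two and is not onto, so $\dim\mathbb G\ge3$.

Choosing the points $z_i$ one after another, we see that the product map has rank at least $\min(n+1,\dim\mathbb G)$ somewhere. By analyticity this holds almost everywhere, and both assertions follow. ∎

#### 2.1.2 Solutions with poles on the boundary

Choose a set $P\subset A$ of $2\hat g+1$ points which are not poles of any $R_j$, and put $\rho=1/\operatorname{dist}(\cdot,P)$. There are integral operators $T$ and $T'$ such that
$$\bar\partial T\beta=\beta,\qquad 2i\,\partial T'f=f\,dV\qquad\text{on }X\setminus P,$$
for $(0,1)$-forms $\beta$ and functions $f$. Their kernels are $O(\operatorname{dist}(z,\zeta)^{-1}+\rho(z))$, where $z$ is the output variable.

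Indeed, for $T'f$ take $\bar\partial$ of the Green potential of $f\,dV-(\int f\,dV)\delta_p$, with $p\in P$. For $T$, Hodge theory solves the equation modulo the finite-dimensional space of harmonic forms. Each harmonic form is $\bar\partial$ of a function $O(\rho)$, since $H^1(X,\mathcal O(P))=0$.

For a measurable function $e$ of modulus one, set
$$S_em=T\big(\bar e\,T'(e\,q_1m)\big).$$
The kernel of $S_e$ is $\int\kappa_0(z,\zeta,z')\,\bar e(\zeta)e(z')\,dV(\zeta)$, where $\kappa_0$ does not depend on $e$ and
$$\int|\kappa_0(z,\zeta,z')|\,dV(\zeta)\le H(z,z'):=C\big(|\log\operatorname{dist}(z,z')|+\rho(z)\big).$$

Give kernels the norm $\|\cdot\|_*$ of $L^{3/2}_z(L^3_{z'})$. This norm is submultiplicative and dominates the operator norm on $L^{3/2}$. Since $\|H(z,\cdot)\|_3\le C\rho(z)$, we have $\|H\|_*<\infty$ and
$$|S_em(z)|\le C\rho(z)\|m\|_{3/2}.\tag{3}$$
By dominated convergence, $S_e$ converges in norm when $e$ converges almost everywhere.

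Suppose that $F$ is admissible and has no pole in $P$, that $e=F/\bar F$, and that $m=1+S_em$. Then $U=Fm$ satisfies $\bar\partial U=\bar F\,T'(eq_1m)$. Hence $\Delta U=q_1U$ outside the finite set $Z\subset A$ formed by $P$ and the poles of $F$. Moreover $|U|\le C/\operatorname{dist}(\cdot,Z)$.

**Lemma 7.** *There are measures $\mu_z\in\mathcal I$, with $\|\mu_z\|\le C\rho(z)$, such that for all but finitely many $D\in\Lambda$ the operator $1-S_{e_D}$ is invertible on $L^{3/2}$ and*
$$\big((1-S_{e_D})^{-1}1\big)(z)=1+\hat\mu_z(D)\quad\text{for almost every }z.$$

**Proof.** Write $S=S_{e_D}$. Expanding the integrals gives $S^n1(z)=\hat\mu^n_z(D)$. Here $\mu_z^n$ is the image, under $\prod_{i\le n}\Theta(z_i)\Theta(\zeta_i)^{-1}$, of an integrable density on $X^{2n}$ that does not depend on $D$. For $n\geq1$ we have $\mu^n_z\in\mathcal I$ by Lemma 6, and $\|\mu_z^n\|\le C_n\rho(z)$. We let $\mu_z^0$ be the Dirac mass $\delta$ at the identity.

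Fix $N$ with $2N-1\ge\dim\mathbb G$, and keep the last variable $z'=z_N$ fixed. Lemma 6 shows that the kernel of $S^N$ is $\hat\Gamma_{z,z'}(D)$, with $\Gamma_{z,z'}\in L^1(\mathbb G)$. The norm $\|\Gamma_{z,z'}\|_1$ is bounded by the $N$-th iterate of $H$.

Put $\Gamma'=\Gamma-\Pi*\Gamma$, where $\Pi$ is a Fejér kernel on $\mathbb G$. By dominated convergence, we can choose $\Pi$ so that the scalar kernel $\|\Gamma'_{z,z'}\|_1$ has $\|\cdot\|_*$-norm less than $1/2$. Outside the finite spectrum of $\Pi$ we have $\hat\Gamma'(D)=\hat\Gamma(D)$. For such $D$ it follows that $\|S^N\|<1/2$ and
$$(1-S)^{-1}=\sum_{l\ge0}S^{Nl}\sum_{n<N}S^n.$$
The required measure is
$$\mu_z=\sum_{0<n<N}\mu_z^n+\sum_{l\ge1}\int_{X^l}\Gamma'_{z,y_1}*\cdots*\Gamma'_{y_{l-1},y_l}*\sum_{n<N}\mu^n_{y_l}\;dV(y_1)\cdots dV(y_l).$$
The $l$-th integral belongs to $L^1(\mathbb G)$ and has norm at most $C2^{-l}\rho(z)$. ∎

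**Lemma 8.** *Let $Z_1\subset A$ and $Z_2\subset B$ be finite. For $j=1,2$, let $u_j$ be a $\tau$-odd solution of $\Delta u_j=q_ju_j$ on $X\setminus Z_j$, with $|u_j|\le C/\operatorname{dist}(\cdot,Z_j)$. Then $\int_MQu_1u_2\,dV=0$.*

**Proof.** For $u_1\in\mathcal E_{q_1}(A)$ and $u_2\in\mathcal E_{q_2}(B)$, this identity is the usual consequence of the equality of the data and Green's formula. It is enough to prove the following claim and to apply it twice, the second time with the indices and the sets exchanged:

*If $f\in L^{3/2}(M)$ is bounded near $Z_1$ and orthogonal to $\mathcal E_{q_1}(A)$, then $\int_Mfu_1\,dV=0$.*

The Dirichlet kernel $\mathcal K$ of $L=\Delta-q_1$ lies in $\mathcal E_{q_1}(A)$. So there is $v\in W^{2,3/2}(M)$ with $Lv=f$ and $v|_{\partial M}=0$. By Green's formula and the Fredholm alternative, $\partial_\nu v$ annihilates every element of $C_c^\infty(A)$ that annihilates $\partial_\nu\mathcal K$. After subtracting an element of $\mathcal K$, we therefore have $\partial_\nu v=0$ on $A$.

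Near $Z_1$, the function $v$ is of class $C^{1,1/2}$. With $r=\operatorname{dist}(\cdot,Z_1)$, this gives $v=O(r^{3/2})$ and $dv=O(r^{1/2})$. Let $\eta_\epsilon$ be a standard cutoff, equal to $0$ for $r\le\epsilon$ and to $1$ for $r\ge2\epsilon$. Then
$$0=\int_Mu_1L(\eta_\epsilon v)\,dV=\int_M\eta_\epsilon u_1f\,dV+O(\epsilon^{1/2}),$$
and the claim follows. ∎

#### 2.1.3 End of the proof

Make the construction of §2.1.2 also for $q_2$, with $A$ and $B$ exchanged and with $1/F$, $\bar e$ in place of $F$, $e$. We distinguish the two sets of objects by indices $1$ and $2$.

Let $D=\sum\alpha_jD_j\in\Lambda^+$ be nonzero and outside the two exceptional sets of Lemma 7. For generic small real numbers $\epsilon_{ji}$, the function
$$F=\prod_j\prod_{i=1}^{\alpha_j}\frac{R_j-\epsilon_{ji}}{1-\epsilon_{ji}R_j}$$
is admissible, and its divisor avoids $P_1\cup P_2$. As the $\epsilon_{ji}$ tend to $0$, the function $e=F/\bar F$ tends to $e_D$ almost everywhere. So the equations for $m_1$ and $m_2$ are solvable when the $\epsilon_{ji}$ are small.

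Apply Lemma 8 to the odd parts of $Fm_1$ and $F^{-1}m_2$. Since $Q$ is even and $F\circ\tau=\bar F$, we obtain
$$\int_XQ\,e\,m_1\,(m_2\circ\tau)\,dV=\int_XQ\,m_1m_2\,dV.$$
By (3), the integrands are dominated by $C\rho_1\rho_2\in L^1$. The identity therefore passes to the limit $e=e_D$. By Lemma 7 it then says that $\hat\lambda(D)=0$, where
$$\lambda=\int_XQ(z)\Big[\delta_{\Theta(z)}*(\delta+\mu_{1,z})*(\delta+\mu_{2,\tau z})-(\delta+\mu_{1,z})*(\delta+\mu_{2,z})\Big]dV(z).$$
After subtracting a trigonometric polynomial from $\lambda$, we have
$$\hat\lambda=0\ \text{ on }\Lambda^+\cup\{0\},\qquad \lambda\in\Theta_*(Q\,dV)+\mathbb C\delta+\mathcal I.$$

Let $O\Subset X_0$ be a coordinate disc on which (i) holds. By (ii), we can write $\lambda=\Theta_*(Q1_O\,dV)+\lambda'$, where $|\lambda'|$ gives no mass to the surface $\Theta(O)$. By the differentiation theorem for mutually singular measures, almost every $w\in O$ satisfies
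$$|\lambda'|\{\theta\ ;\ \operatorname{dist}(\theta,\Theta(w))<r\}=o(r^2).\tag{4}$$
Fix such a point $w$ which is also a Lebesgue point of $Q$. Take $c_j>0$ as in (2), with sum $1/2$, and put
$$\kappa(\theta)=\tfrac12+\sum_jc_j\,\big(\theta\,\Theta(w)^{-1}\big)^{D_j}.$$

The $D_j$ generate $\Lambda$, so $|\kappa(\theta)|\le\exp(-c\operatorname{dist}(\theta,\Theta(w))^2)$ for some $c>0$. By (2),
$$\kappa(\Theta(z))=1-\mathcal Q(z-w)+O(|z-w|^3),$$
where $\mathcal Q$ is a complex-valued quadratic form on $\mathbb R^2$ with positive definite real part. Now $\kappa^n$ has its spectrum in $\Lambda^+\cup\{0\}$, and so
$$0=n\int_OQ\,(\kappa\circ\Theta)^n\,dV+n\int\kappa^n\,d\lambda'.$$
The second term tends to $0$ by (4). After rescaling by $\sqrt n$, the first tends to a positive multiple of $Q(w)\int_{\mathbb R^2}e^{-\mathcal Q}$. This Gaussian integral is nonzero, so $Q(w)=0$. Such discs $O$ cover almost all of a neighbourhood of $w_0$, and Theorem 1 is proved. ∎

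### 2.2 Proof of Theorem 2

Sufficiency is Theorem 1 with $g=0$. Suppose that $A$ and $B$ do not interlace. They are then disjoint. For $b\in B$, the smallest subarc of $\partial\Omega\setminus\{b\}$ containing $A$ does not meet $B$. Hence $A$ and $B$ lie in two complementary open arcs. By conformal mapping, it suffices to treat the unit disc, with $A$ the upper and $B$ the lower open half-circle.

For two solutions $f_1,f_2$ of $\Delta f=qf$, let $W(f_1,f_2)$ be a primitive of the closed form $*(f_1\,df_2-f_2\,df_1)$. It is constant on each boundary arc where $f_1$ and $f_2$ both vanish.

**Lemma 9 (Double Moutard transformation).** *Let $\phi_1,\phi_2,u$ solve $\Delta f=qf$, with $\phi_1,\phi_2$ real. Suppose that $E=W(\phi_1,\phi_2)$ has no zero, and put $W_j=W(\phi_j,u)$. Then*
$$\tilde u=u+\frac{\phi_1W_2-\phi_2W_1}{E}$$
*solves $\Delta\tilde u=(q-2\Delta\log|E|)\,\tilde u$.*

**Proof.** Put $Y=E\tilde u$, $J=d\phi_1\wedge d\phi_2$ and $\Xi=\phi_1\,d\phi_2\wedge du+\phi_2\,du\wedge d\phi_1+uJ$. Since $u\,dE+\phi_1dW_2-\phi_2dW_1=0$, we have $dY=E\,du+W_2\,d\phi_1-W_1\,d\phi_2$. It follows that
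$$\Delta Y\,dV=qY\,dV+2\Xi,\qquad\Delta E\,dV=-2J,\qquad\nabla E\cdot\nabla Y\,dV=E\,\Xi-YJ.$$
Hence $E\Delta Y-2\nabla E\cdot\nabla Y+Y\Delta E=qEY$, which is the stated equation for $Y/E$. ∎

**Lemma 10.** *There are a real number $\lambda$, not a Dirichlet eigenvalue of the disc, and a nonzero real solution $\phi$ of $\Delta\phi=-\lambda\phi$ with the following properties. The function $\phi$ is smooth on the closed disc minus $\{1\}$ and vanishes on the circle minus $\{1\}$. For $i=0,1$,*
$$|\nabla^i\phi|\le C|z-1|^{-1-i},\qquad|\nabla^i\phi|\le C|z+1|^{3-i}\ \text{ near }-1.$$

**Proof.** Let $P_0\in L^{3/2}$ be the Poisson kernel with pole at $1$. Using the Dirichlet resolvent, put $P_\lambda=P_0+\lambda(-\Delta-\lambda)^{-1}P_0$. The difference $P_\lambda-P_0$ is bounded, so the first estimate follows from scaled elliptic estimates.

The function $\lambda\mapsto\partial_\nu P_\lambda(-1)$ is meromorphic, and real on the real axis. At an eigenvalue $\lambda_*$ with real orthonormal eigenfunctions $f$, we have $\lambda_*\int fP_0=-\partial_\nu f(1)$. The polar part there is thus
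$$(\lambda-\lambda_*)^{-1}\sum_f\partial_\nu f(1)\,\partial_\nu f(-1).$$

The squares of the Bessel zeros $j_{2,1}\approx5.14$ and $j_{0,2}\approx5.52$ are consecutive eigenvalues. Their eigenfunctions are invariant under $z\mapsto-z$, so both residues are positive. Consequently $\partial_\nu P_\lambda(-1)=0$ for some $\lambda$ strictly between these eigenvalues. Take $\phi=P_\lambda$.

By symmetry under $z\mapsto\bar z$, the tangential derivative of $\partial_\nu\phi$ also vanishes at $-1$. The boundary condition and the equation then force the whole $2$-jet of $\phi$ to vanish there. ∎

*Proof of (a).* Take $q=-\lambda$, $\phi_1(z)=\phi(z)$ and $\phi_2(z)=\phi(-z)$. Let $W=W(\phi_1,\phi_2)$. By Lemma 10, both $dW$ and $\Delta W\,dV=-2\,d\phi_1\wedge d\phi_2$ are bounded. So $W$ is continuous on the closed disc, and we can normalise it to vanish on the circle. It is not identically zero, because $\phi_1$ and $\phi_2$ are not proportional.

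For small $\epsilon\geq0$, the potential
$$q_\epsilon=-\lambda-2\Delta\log(1+\epsilon W)$$
is uniformly close to $-\lambda$. Thus $0$ is not a Dirichlet eigenvalue of $-\Delta+q_\epsilon$. These potentials are pairwise distinct, since a continuous harmonic function that vanishes on the circle is zero.

Let $u\in\mathcal E_{-\lambda}(A)$ and $\epsilon>0$. Apply Lemma 9 with $E=\epsilon^{-1}+W$, normalising $W_1$ and $W_2$ to vanish on $B$. Near $1$, with $r=|z-1|$, we have $u=O(r)$. Hence $dW_1=O(r^{-1})$ and $dW_2=O(r^3)$. Integrating from $B$ along circles centred at $1$ gives $W_1=O(1)$ and $W_2=O(r^4)$. So $\tilde u-u$ is $O(r^3)$ and its gradient is $O(r^2)$. The same holds at $-1$.

Thus $\tilde u-u\in H_0^1$. On $B$ all four functions $\phi_j,W_j$ vanish, so $\partial_\nu\tilde u=\partial_\nu u$ there. Both sets of data are graphs over $C_c^\infty(A)$, and therefore $C_{q_\epsilon}(A,B)=C_{-\lambda}(A,B)$.

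*Proof of (b).* Take $q=-j_{1,1}^2$, and let $\phi_1,\phi_2$ be independent real Dirichlet eigenfunctions for this double eigenvalue. Add a large constant to make $E=W(\phi_1,\phi_2)$ positive. As above, $\tilde q=q-2\Delta\log E$ is different from $q$ and $C_q(A,B)\subset C_{\tilde q}(A,B)$. All the functions involved are now smooth on the closed disc.

Lemma 9 with $u=0$ shows that the $\phi_j/E$ are Dirichlet eigenfunctions for $\tilde q$. Moreover $-1/E$ is a determination of $W(\phi_1/E,\phi_2/E)$. The corresponding transformation takes $\tilde q$ back to $q$, which gives the reverse inclusion. ∎

### 2.3 Proofs of Proposition 4 and Theorem 3

Reflection across the boundary reduces the Neumann function to a Green function with an interior pole. The following facts are therefore classical [6, 17].

- The function $N_\sigma$ is symmetric, and continuous off the diagonal of $\overline\Omega\times\overline\Omega$.
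- Near the diagonal it is comparable to $\log(1/|x-y|)$.
- Up to a constant, $u_\phi=\int N_\sigma(\cdot,y)\phi(y)\,ds(y)$.

Concentrating the currents at points shows that the transfer form on $(A,B)$ determines $r_\sigma$ on $A^2\times B^2$. Conversely, the full function $r_\sigma$ determines the full Neumann-to-Dirichlet map. Like the energy form, $r_\sigma$ is invariant under quasiconformal changes of variables.

#### 2.3.1 Proof of Proposition 4

Call a *voltage* a function $u=c+\sum c_jN_\sigma(\cdot,p_j)$, where the $p_j$ are finitely many points of $A$ and the real currents $c_j$ have sum zero. By hypothesis, there is a unique voltage $\tilde u$ for $\tilde\sigma$ that has the same currents and equals $u$ on $B$. The map $u\mapsto\tilde u$ is linear.

Let $a_1,b_1,a_2,b_2$ be interlacing points. Map $\Omega$ conformally onto the upper half-plane so that $a_1=\infty$, and so that $b_1,b_2$ become points $b<b'$ with
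$$0<b<b'<1,\qquad[0,b]\cup[b',1]\subset B.$$
Put $I=[b,b']$. Let $K$ be an ellipticity bound for both conductivities. Let $\mathcal F$ be the family of $K$-quasiconformal self-maps of the half-plane that fix $0,1,\infty$. It is a compact family of homeomorphisms of the closure; see [1] for this and for the Stoilow factorisation.

**Lemma 11.** *Every voltage can be written $u=h\circ\chi$, with $\chi\in\mathcal F$ and*
$$h(z)=\mathrm{const}-\frac1\pi\sum_{p_j\ne\infty}c_j\log|z-\chi(p_j)|.$$

**Proof.** Assume that $u$ is nonconstant, and omit the zero currents. Let $v$ be the stream function of $\sigma\nabla u$. It is constant on the boundary arcs between the $p_j$, and its jumps are given by the $c_j$.

The map $u+iv$ is $K$-quasiregular, so it equals $f\circ\chi$ with $f$ holomorphic and $\chi\in\mathcal F$. By Schwarz reflection, $h=\operatorname{Re}f$ is harmonic on the sphere minus the points $\chi(p_j)$. At each of these points it tends to $+\infty$ or to $-\infty$, so its singularities are logarithmic. Their coefficients are read from the jumps of $\operatorname{Im}f$. ∎

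Choose nodes $0=s_0<s_1<\dots<b$ and $1=t_0>t_1>\dots>b'$. Choose distinct finite points $p_0,p_1,\ldots$ of $A$, tending to $\infty$, with $|\chi(p_j)|\ge3$ for all $\chi\in\mathcal F$.

Let $V_n$ be the space of voltages with currents at $\infty,p_0,\dots,p_n$. It has dimension $n+2$. For a nonconstant $u\in V_n$, Lemma 11 gives
$$h'(x)=\frac{\mathcal P(x)}{\prod_{j\le n}(x-\chi(p_j))},\qquad\mathcal P\neq0,\quad\deg\mathcal P\le n.\tag{5}$$
By Rolle's theorem, $u$ has at most $n+1$ zeros in $[0,1]$. So interpolation at $n+2$ points of $[0,1]$ is uniquely solvable in $V_n$.

For $j+l=n$, let $Y_{j,l}\in V_n$ be equal to $0$ at $s_0,\dots,s_j$ and to $1$ at $t_0,\dots,t_l$. The nodes lie in $B$, so $\tilde Y_{j,l}$ is the corresponding interpolant for $\tilde\sigma$.

**Lemma 12.** *The functions $Y_{j,l}$, and likewise the $\tilde Y_{j,l}$, have the following properties.*

*(i) $Y_{j,l}$ increases strictly from $0$ to $1$ on $[s_j,t_l]$.*

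*(ii) $Y_{j,l+1}\ge Y_{j+1,l}$ on $I$, and $Y_{j,l}$ is a strict convex combination of these two voltages.*

*(iii) For $x<x'$ in $I$ and $n=j+l\geq1$, we have $Y_{j,l}(x)(1-Y_{j,l}(x'))\le C(x,x')/n$.*

**Proof.** Write $Y_{j,l}=h\circ\chi$. Rolle's theorem places all $n$ zeros $\xi_i$ of $\mathcal P$ in $\chi((0,s_j))\cup\chi((t_l,1))$. This gives (i).

The elements of $V_{n+1}$ that satisfy the conditions defining $Y_{j,l}$ form an affine line. This line contains the three voltages in (ii). The difference $Y_{j,l+1}-Y_{j+1,l}$ is positive at $s_{j+1}$ by (i). It vanishes at $n+2$ nodes, and hence nowhere else in $[0,1]$. So it is positive on $(s_j,t_l)$. Now write
$$Y_{j,l}=\vartheta\,Y_{j,l+1}+(1-\vartheta)\,Y_{j+1,l}.$$
Evaluation at $s_{j+1}$ gives $\vartheta>0$, and evaluation at $t_{l+1}$ gives $\vartheta<1$.

Finally, $h'$ is a probability density on $\chi([s_j,t_l])\subset[0,1]$. By (5),
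$$(\log h')''=-\sum_{i=1}^n\frac1{(x-\xi_i)^2}+\sum_{i=0}^n\frac1{(x-\chi(p_i))^2}\le-n+\frac{n+1}4\le-\frac n2 .$$
By the Brascamp–Lieb inequality [18], this density has variance at most $2/n$. Comparing two independent samples, we get
$$Y_{j,l}(x)\,(1-Y_{j,l}(x'))\,(\chi(x')-\chi(x))^2\le2/n.$$
Compactness of $\mathcal F$ now gives (iii). ∎

Put $y=Y_{0,0}$. The functions $y$ and $\tilde y$ are strictly increasing on $I$ and agree on $B\cap I$. Hence $\psi=\tilde y^{-1}\circ y$ is an increasing homeomorphism of $I$ that fixes $B\cap I$.

**Lemma 13.** *For every $u\in V_m$, we have $u=\tilde u\circ\psi$ on $I$.*

**Proof.** Evaluation at $s_0,\dots,s_{n+1}$ shows that $1$ and the $Y_{j,n-j}$ form a basis of $V_n$. For $n\ge m$, write
$$u=u(0)+\sum_{j=0}^nd^n_j(u)\,Y_{j,n-j}.$$
By Lemma 12(ii), the numbers $d_j^n(y)$ are positive and have sum $1$. An inequality $|d^n_j(u)|\le C\,d_j^n(y)$ holds for $n=m$. By the same lemma it persists, with the same $C$, for all larger $n$.

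Divide $[0,1]$ into consecutive intervals of lengths $d_0^n(y),\dots,d^n_n(y)$. On the $j$-th interval, put $f_n=d_j^n(u)/d_j^n(y)$ and $\eta_n^x=Y_{j,n-j}(x)$. For $x\in I$, the step function $\eta^x_n$ is nonincreasing with values in $[0,1]$, and
$$u(x)-u(0)=\int_0^1f_n\,\eta_n^x,\qquad y(x)=\int_0^1\eta_n^x,\qquad|f_n|\le C.$$
For $x<x'$ in $I$, Lemma 12(iii) gives
$$\int_0^1\eta^x_n(1-\eta_n^x)\le\frac{C(x,x')}n+y(x')-y(x).$$
Let $n\to\infty$, and then let $x'$ decrease to $x$. The left side tends to $0$. By Helly's theorem, $\eta_n^x$ therefore converges in $L^1$ to the indicator function of $[0,y(x)]$. Consequently
$$u(x)-u(0)=\lim_{n\to\infty}\int_0^{y(x)}f_n\qquad(b\le x<b').$$
Since $u\mapsto\tilde u$ is linear, the same functions $f_n$ serve for $\tilde u$ and $\tilde y$. The lemma follows. ∎

**Lemma 14.** *The map $\psi$ fixes $A\cap I$, and $u=\tilde u\circ\psi$ on $I$ for every voltage $u$.*

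**Proof.** By Lemma 13 and linearity, it suffices to treat the voltage $u$ of a unit current from $a\in A$ to $\infty$, where $a$ is not one of the $p_j$.

Let $x\in I$ with $x<a$. Let $u_n\in V_n$ interpolate $u$ at $s_0,\dots,s_{n+1}$. Write $u-u_n=h\circ\chi$ and $\alpha=\chi(a)$. The derivative $h'$ has residue $-1/\pi$ at $\alpha$, and it has $n+1$ zeros $\xi_j$ in $(0,\chi(s_{n+1}))$. Counting degrees, we find
$$h'(t)=\frac1{\pi(\alpha-t)}\prod_{j=0}^n\frac{t-\xi_j}{\alpha-\xi_j}\cdot\frac{\alpha-\chi(p_j)}{t-\chi(p_j)}.$$

Let $\chi(s_{n+1})\le t\le\chi(x)$. The first quotient in each factor lies between $0$ and $\chi(x)/\chi(a)$, and this bound is less than $1$ uniformly on $\mathcal F$. The second quotient is bounded and tends uniformly to $1$ as $j\to\infty$. So $h'\to0$ uniformly on this interval. Since $h$ vanishes at its left endpoint, $u_n(x)\to u(x)$.

The same argument applies to $\tilde u$, whose interpolants are the $\tilde u_n$. By Lemma 13, we obtain $u(x)=\tilde u(\psi x)$ whenever $x$ and $\psi x$ are both less than $a$. Using the nodes $t_l$, we obtain the same equality when both are greater than $a$.

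If $b<a<b'$, let $x$ increase to $\min(a,\psi^{-1}a)$. If $\psi(a)\neq a$, exactly one side of the equality becomes infinite, which is impossible. So $\psi(a)=a$. Thus in every case $x$ and $\psi x$ lie on the same side of $a$. ∎

Now exchange the roles of $a_1$ and $a_2$ to treat the other arc joining $b_1$ to $b_2$. We obtain an orientation-preserving homeomorphism $\psi$ of $\partial\Omega$ that fixes $A\cup B$ and satisfies $u=\tilde u\circ\psi$ for all voltages.

It remains to extend $\psi$. Apply Lemma 11 to the voltages of a unit current from $a_2$ to $a_1=\infty$, and call the two resulting maps $\chi$ and $\tilde\chi$. The equality $u=\tilde u\circ\psi$ says that $\tilde\chi\circ\psi=\ell\circ\chi$ on the real line, for some increasing affine map $\ell$. Then $\Psi=\tilde\chi^{-1}\circ\ell\circ\chi$ is a quasiconformal extension of $\psi$. Proposition 4 is proved. ∎

#### 2.3.2 Proof of Theorem 3

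Suppose that $A$ and $B$ interlace. Apply Proposition 4 and replace $\tilde\sigma$ by $(\Psi^{-1})_*\tilde\sigma$. The transfer resistances now agree on $A^2\times(\partial\Omega)^2$. By symmetry of the Neumann function, they agree on $(\partial\Omega)^2\times A^2$.

The sets $\partial\Omega$ and $A$ interlace, so Proposition 4 applies again. This time the map it provides fixes all of $\partial\Omega$. Hence the full Neumann-to-Dirichlet maps agree, and so do the Dirichlet-to-Neumann maps. The theorem of Astala, Lassas and Päivärinta gives the first assertion.

If both conductivities are scalar, the relation $\tilde\sigma=\Psi_*\sigma$ forces $\Psi$ to be conformal. Since $\Psi$ fixes an arc, it is the identity.

Suppose finally that $A$ and $B$ do not interlace. We use the isospectral mechanism of [7]. Map $\Omega$ conformally onto the strip $\{0<x<1\}$, so that $A\subset\{x=0\}$ and $B\subset\{x=1\}$. Take $\sigma=\gamma(x)$, with $\gamma$ smooth and positive on $[0,1]$.

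For $j=0,1$, let $w_j$ solve $(\gamma w')'=\xi^2\gamma w$ with $w_j(j)=1$ and $w_j'(j)=0$. A Fourier transform along the strip shows that the transfer form is
$$\frac1{2\pi}\int_{\mathbb R}\frac{\hat\phi(\xi)\,\hat\psi(-\xi)}{\mathcal W(\xi)}\,d\xi,\qquad\mathcal W=\gamma\,(w_0'w_1-w_0w_1').$$
The Wronskian $\mathcal W$ is independent of $x$. Its only real zero is a double zero at $\xi=0$, which is cancelled because $\phi$ and $\psi$ have mean zero. It is unchanged when $\gamma(x)$ is replaced by $\gamma(1-x)$. Any $\gamma$ that is not symmetric therefore gives the required pair of conductivities. ∎
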